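\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newenvironment{proof}{\medskip\noindent{\bf Proof:}\hspace{1mm}}{\hfill$\Box$\medskip}
\newenvironment{proofof}[1]{\medskip\noindent{\bf Proof of #1:}\hspace{1mm}}{\hfill$\Box$\medskip}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\FF{\mathbb{F}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\st}{st}

\title{\vspace{-0.7cm}Topological expanders from Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Conlon's conjecture that his $3$-uniform hypergraphs, built from Cayley graphs over $\ZZ_2^t$, have the topological overlap property. More generally, any $k$ commuting expanders on a common vertex set span a $k$-dimensional complex with this property, the constant depending only on $k$ and the spectral gap. This gives random topological expanders of polylogarithmic degree in every dimension, and it turns every bounded-degree expanding Cayley graph into a two-dimensional topological expander of bounded degree. We also construct Cayley hypergraphs over $\ZZ_2^t$ which are coboundary expanders and have $O(t^2)$ triples at each vertex, which is best possible.
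\end{abstract}

\section{Introduction}

However an expander graph is drawn on the real line, some point is covered by a positive proportion of its edges. Gromov~\cite{G10} made this observation the basis for a notion of high-dimensional expansion. A finite $k$-dimensional cell complex $X$ has the {\it $c$-topological overlap property} if, for every continuous map $\varphi : X \rightarrow \RR^k$, some point lies in the images of at least a $c$-proportion of the closed $k$-cells. We apply the same term to a $(k+1)$-uniform hypergraph, viewed as a simplicial complex, and call a family for which $c$ is bounded away from zero a family of {\it topological expanders}.

Gromov proved that complete hypergraphs are topological expanders and asked for examples of bounded degree. These were found by Kaufman, Kazhdan and Lubotzky~\cite{KKL16} for $k = 2$ and by Evra and Kaufman~\cite{EK16} for all $k$, using Ramanujan complexes. Even the stronger property of coboundary expansion is now known to be attainable with bounded degree in every dimension~\cite{O26}. Simple or random constructions have been much harder to come by. For instance, the recent combinatorial construction of Hopkins and Ray~\cite{HR26} has degree $2^{O(\sqrt{\log n})}$, where $n$ is the number of vertices.

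Conlon~\cite{C19} proposed a random model of polylogarithmic degree. For $S \subseteq \ZZ_2^t$, let $H(\ZZ_2^t, S)$ be the $3$-uniform hypergraph on $\ZZ_2^t$ whose triples are the sets $\{x + s_1, x + s_2, x + s_3\}$ with $s_1, s_2, s_3 \in S$ distinct. Call $S$ a {\it Sidon set} if its two-element subsets have distinct sums, and write $\lambda(\cdot)$ for the largest absolute value of a non-trivial eigenvalue of a regular graph. When $S$ is a Sidon set and $\lambda(\Cay(\ZZ_2^t, S))$ is small, Conlon proved the overlap property for maps which are affine on each triple, and he conjectured that it holds for all continuous maps. The usual route to such a statement is through cosystolic expansion~\cite{DKW18}, but Gundert and Luria showed that these hypergraphs are not cosystolic expanders (see the note added to~\cite{C19}). We prove the conjecture, assuming only a spectral gap.

\begin{theorem} \label{thm:conlon}
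There is an absolute constant $c > 0$ such that, if $S \subseteq \ZZ_2^t$ is a Sidon set with $|S| \geq 3$ and $\lambda(\Cay(\ZZ_2^t, S)) \leq (1 - \epsilon)|S|$, then $H(\ZZ_2^t, S)$ has the $c\epsilon^2$-topological overlap property.
\end{theorem}

The only feature of $\ZZ_2^t$ that matters here is that translations commute. Let $S$ be a finite family of permutations of a finite set $\Omega$, with repetitions allowed, and put $A_S u(x) = \EE_{a \in S}\, u(ax)$. For $0 < \epsilon \leq 1$, we say that $S$ has {\it gap $\epsilon$} if $\langle u, A_S u \rangle \leq (1 - \epsilon) \|u\|^2$ for all $u : \Omega \rightarrow \RR$ of mean zero. Families $S_1, \dots, S_k$ {\it commute} if $ab = ba$ whenever $a \in S_i$, $b \in S_l$ and $i \neq l$.

Commuting families span a cube complex $Y(\Omega; S_1, \dots, S_k)$, as in~\cite{DLV24}. For each $I \subseteq [k]$, each $s \in S_I := \prod_{i \in I} S_i$ and each $x \in \Omega$, it has a cell $(x, s)$, a copy of $[0,1]^I$. Writing $s_{-i}$ for $s$ with its $i$th entry removed, we glue the facets of $(x,s)$ on which the $i$th coordinate equals $0$ and $1$ to the cells $(x, s_{-i})$ and $(s_i x, s_{-i})$, respectively. Our main result is the following.

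\begin{theorem} \label{thm:main}
For every $k$ there is $c_k > 0$ such that, if $S_1, \dots, S_k$ are commuting families of permutations of $\Omega$, each with gap $\epsilon$, then $Y(\Omega; S_1, \dots, S_k)$ has the $c_k \epsilon^k$-topological overlap property.
\end{theorem}

The constant does not depend on the sizes of the families, and the exponent of $\epsilon$ is sharp. As a first consequence, we get a random model in every uniformity. Let $P_k(\ZZ_2^t, S)$ be the hypergraph whose edges are the sets
\[\{x,\ x + s_1,\ x + s_1 + s_2,\ \dots,\ x + s_1 + \dots + s_k\}\]
with $x \in \ZZ_2^t$ and $s_1, \dots, s_k \in S$ distinct.

\begin{corollary} \label{cor:random}
For every $k$ there is $c > 0$ such that, if $S$ consists of $8kt$ independent uniformly random elements of $\ZZ_2^t$, then a.a.s.~$P_k(\ZZ_2^t, S)$ is a $(k+1)$-uniform hypergraph with the $c$-topological overlap property. It has $n = 2^t$ vertices, each lying in $O_k(\log^k n)$ edges.
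\end{corollary}

In dimension two, we can do better. Left and right multiplication commute in any group $G$. Given $S \subseteq G$, we may therefore take $S_1$ and $S_2$ to consist of the maps $x \mapsto ax$ and $x \mapsto xa^{-1}$ with $a \in S$. These families are conjugate under inversion, so they have the same gap. The resulting square complex is a version of the {\it left-right Cayley complex} of Dinur, Evra, Livne, Lubotzky and Mozes~\cite{DELLM22}. Cutting each square into a fixed number of triangles gives the following.

\begin{corollary} \label{cor:bounded}
If $S$ is a subset of a finite group $G$ with gap $\epsilon$, then the left-right Cayley complex can be triangulated so that each vertex lies in $O(|S|^2)$ triples and the $\Omega(\epsilon^2)$-topological overlap property holds.
\end{corollary}

Thus every family of bounded-degree expanding Cayley graphs answers Gromov's question for $k = 2$. For example, by a theorem of Bourgain and Gamburd~\cite{BG08}, we may take $S$ to be two random elements of $SL_2(\FF_p)$.

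Conlon also hoped that his hypergraphs would be coboundary expanders, in the sense of~\cite{G10, LM06}. They are not, but we will show that other hypergraphs over $\ZZ_2^t$ of polylogarithmic degree are. By a {\it Cayley hypergraph} over $\ZZ_2^t$ we mean a non-empty, translation-invariant multiset of triples. We sample an edge by choosing a random pair inside a random triple. For an $\FF_2$-valued function on vertices, edges or triples, $\|\cdot\|$ denotes the probability that it is non-zero, and $\delta$ is the usual coboundary, so that $\delta g(xy) = g(x) + g(y)$ and $\delta\alpha(xyz) = \alpha(xy) + \alpha(yz) + \alpha(xz)$. The hypergraph is an {\it $\epsilon$-coboundary expander} if
\[\|\delta g\| \geq \epsilon \min(\|g\|, 1 - \|g\|) \quad \textrm{and} \quad \|\delta \alpha\| \geq \epsilon \min_{g'} \|\alpha + \delta g'\|\]
for all functions $g$ on vertices and $\alpha$ on edges.

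The Alon--Roichman theorem~\cite{AR94} shows that the least degree of an expanding Cayley graph over $\ZZ_2^t$ is $\Theta(t)$. We determine the corresponding quantity one dimension up.

\begin{theorem} \label{thm:cob}
There is $\epsilon > 0$ such that, for infinitely many $t$, some Cayley hypergraph over $\ZZ_2^t$ is an $\epsilon$-coboundary expander with $O(t^2)$ triples at each vertex, counted with multiplicity. Conversely, a Cayley hypergraph over $\ZZ_2^t$ which is an $\epsilon$-coboundary expander for some $\epsilon > 0$ has at least $\frac{3}{8}t(t-1)$ distinct triples at each vertex.
\end{theorem}

To our knowledge, the sparsest Cayley coboundary expanders over $\ZZ_2^t$ known before were those of Dikstein, Liu and Wigderson~\cite{DLW24}, with degree $2^{\gamma t}$ and expansion $\Omega(\gamma')$ for small positive constants $\gamma$ and $\gamma'$. Those authors also showed that Golowich's complexes~\cite{G23}, of degree $2^{O(\sqrt t)}$, are cosystolic and hence topological expanders. Their examples have spectrally expanding links and allow other coefficient groups, neither of which we claim. For spectral expansion of the links, Mao~\cite{M26} recently obtained degree $t^{O(1)}$ in dimension two.

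The proof of Theorem~\ref{thm:main} follows Gromov's scheme of filling cycles one dimension at a time~\cite{DKW18, G10}, but over $\RR$ rather than $\FF_2$. (Real spectral gaps have also been used to prove waist inequalities by Bader and Sauer~\cite{BS24}.) We prune the complex around each fibre of $\varphi$, using a hierarchy of thresholds like that in~\cite{EK16}, and find fillings inside what remains by a cubical form of Garland's method~\cite{G73, JL00}. We only ever fill cycles which are `balanced', and this lets us ignore the small cocycles that rule out cosystolic expansion. The closest earlier work is that of Dinur, Lin and Vidick~\cite{DLV24}, who proved expansion in characteristic two for such cube complexes. Their constants decay as the families grow and their method needs a spare dimension, so it gives neither Theorem~\ref{thm:conlon} nor Corollary~\ref{cor:bounded}.

Theorem~\ref{thm:cob} is proved differently, by turning a locally testable code into a coboundary expander. The local step uses minimal cochains, as in~\cite{EK16, KKL16}. The global step builds a group from approximate symmetries, an idea which also appears in work of Kun and Thom~\cite{KT19}.

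\section{Proofs}

We begin with the case of Theorem~\ref{thm:main} where the expansion is very strong. Fix $k$ and set
\[\eta_j = \frac{(4k)^{j-k+1}}{8k^2} \quad (0 \leq j < k), \qquad \lambda = \frac{\eta_0}{16k}, \qquad c_0 = \left(\frac{\lambda \eta_0}{8k}\right)^k.\]
Until the end of Lemma~\ref{lem:strong}, we assume that $Y = Y(\Omega; S_1, \dots, S_k)$ satisfies
\begin{equation} \label{eq:strong}
\|A_{S_i} u\| \leq \lambda \|u\| \quad \textrm{for all $i$ and all $u$ of mean zero.}
\end{equation}
Writing $\mu$ for density in $\Omega$, the expander mixing lemma then gives, for all $U, W \subseteq \Omega$ and either choice of sign,
\begin{equation} \label{eq:mix}
\PP_{x \in \Omega,\, a \in S_i}[x \in U,\ a^{\pm 1} x \in W] \leq \mu(U)\mu(W) + \lambda \sqrt{\mu(U)\mu(W)}.
\end{equation}

We call $s$ the {\it type} of the cell $\sigma = (x, s)$. If $s \in S_I$, $i \notin I$ and $a \in S_i$, let
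\[\sigma^{a,+} = (x, (s,a)) \quad \textrm{and} \quad \sigma^{a,-} = (a^{-1}x, (s,a)).\]
The facets of $\sigma^{a,\pm}$ are $\sigma$, the {\it opposite facet} $(a^{\pm 1}x, s)$ and the cells $\nu^{a,\pm}$ with $\nu$ a facet of $\sigma$. For a fixed $i$ and a fixed sign, the family $(\sigma^{a,\pm})_{a \in S_i}$ is a {\it fan} at $\sigma$, so there are at most $2k$ fans at each cell. A subcomplex $K$ of $Y$ is {\it thick} if, for all $j < k$, every fan at every $j$-cell of $K$ has at most an $\eta_j$-proportion of its cells outside $K$.

\begin{lemma} \label{lem:prune}
If $Z$ contains less than a $c_0$-proportion of the $k$-cells of $Y$, then some non-empty thick subcomplex contains no cell of $Z$.
\end{lemma}

\begin{proof}
Delete the cells of $Z$. While the remaining complex is not thick, choose a remaining cell of least dimension at which the condition fails, and delete it together with all cells having it as a face. Let $F_j$ be the set of chosen $j$-cells and let $F_k = Z$. Any other deleted cell has a deleted facet. Let $f_j$ be the sum, over all $I$ of size $j$, of the density of $F_j$ in $\Omega \times S_I$. The deleted vertices are exactly those in $F_0$, so it suffices to show that $f_j \leq \frac{8k}{\lambda\eta_0} f_{j+1}$ for all $j < k$, since then $f_0 < 1$.

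Consider the moment when $\sigma \in F_j$ is chosen, and a fan at $\sigma$ of which more than an $\eta_j$-proportion has been deleted. Suppose that $\sigma^{a,\pm}$ has been deleted, that it is not in $F_{j+1}$ and that its opposite facet has not been chosen. Then some cell $\nu^{a,\pm}$, with $\nu$ a facet of $\sigma$, has been deleted. Indeed, some facet of $\sigma^{a,\pm}$ has been deleted, and if this is the opposite facet, then that cell has a deleted facet, which is in turn a facet of some $\nu^{a,\pm}$. The $2j$ facets $\nu$ are still present and satisfy the thickness condition, by the choice of $\sigma$. These cells therefore make up at most a proportion $2j\eta_{j-1} \leq \eta_j/2$ of the fan, and there are none if $j = 0$. Let $\ell(\sigma)$ be the sum, over all fans at $\sigma$, of the proportion of the fan lying in $F_{j+1}$. We have shown that every $(x,s) \in F_j$ satisfies
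\begin{equation} \label{eq:load}
\frac{\eta_j}{2} \leq \ell(x,s) + \sum_{i \notin I,\, \pm} \PP_{a \in S_i}[(a^{\pm 1}x, s) \textrm{ was chosen before } (x,s)].
\end{equation}

Fix a type $s \in S_I$ with $|I| = j$ and let $U = \{x : (x,s) \in F_j\}$. Let $U'$ consist of the first $\min(|U|, \lceil \lambda |\Omega| \rceil)$ elements of $U$ to be chosen, and let $U''$ be $U'$ without its last element. Then $\mu(U') \geq \lambda \mu(U)$ and $\mu(U'') \leq \lambda$. Summing \eqref{eq:load} over $U'$ and applying \eqref{eq:mix} to $U'$ and $U''$ gives
\[\frac{\eta_j}{2} \mu(U') \leq \EE_x \ell(x,s) + 4k\lambda \mu(U') \leq \EE_x \ell(x,s) + \frac{\eta_j}{4} \mu(U').\]
Hence $\mu(U) \leq \frac{4}{\lambda \eta_0} \EE_x \ell(x,s)$. Averaging over $s$ and summing over $I$ completes the proof, since $\sum_{|I| = j} \EE_{x,s} \ell(x,s) = 2(j+1) f_{j+1}$.
\end{proof}

We now consider real cellular chains on $Y$. With the sign $e(i,I) = (-1)^{|\{l \in I : l < i\}|}$, the boundary operator is
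\[\partial (x,s) = \sum_{i \in I} e(i,I) \big( (s_i x, s_{-i}) - (x, s_{-i}) \big).\]
Call a chain {\it balanced} if its coefficients on the cells of each type sum to zero. Every boundary is balanced. The next lemma gives a converse inside any thick subcomplex. Here every $0$-chain counts as a cycle.

\begin{lemma} \label{lem:fill}
If $K$ is thick and $j < k$, then every balanced $j$-cycle on $K$ is the boundary of a chain on $K$. If $j + 1 < k$, this chain may be taken to be balanced.
\end{lemma}

\begin{proof}
Identify a chain with the function $\alpha$ whose value at $(x,s) \in \Omega \times S_I$ is $|\Omega||S_I|$ times the coefficient of that cell, and use the inner product $\langle \alpha, \beta \rangle = \sum_I \EE_{x \in \Omega, s \in S_I} \alpha(x,s)\beta(x,s)$. The adjoint of $\partial$ is then $D = \sum_i D_i$, where, for $s \in S_I$,
\[D_i \alpha(x,s) = e(i,I) \big( \alpha(s_i x, s_{-i}) - \alpha(x, s_{-i}) \big)\]
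if $i \in I$ and $D_i\alpha(x,s) = 0$ otherwise. For $i \notin I$, we have
\[D_i^* \beta(x,s) = e(i,I)\, \EE_{a \in S_i} \big( \beta(a^{-1}x, (s,a)) - \beta(x, (s,a)) \big).\]
Since the families commute, $D_i D_l^* + D_l^* D_i = 0$ for $i \neq l$, and so
\[\|D\alpha\|^2 + \|\partial \alpha\|^2 = \sum_i \left( \|D_i \alpha\|^2 + \|D_i^* \alpha\|^2 \right).\]
If $\alpha$ is balanced, then each function $\alpha(\cdot, s)$ has mean zero. By \eqref{eq:strong}, for $s \in S_I$ and $i \notin I$,
\[\EE_{x,\, a \in S_i} (\alpha(ax,s) - \alpha(x,s))^2 \geq 2(1 - \lambda)\, \EE_x \alpha(x,s)^2.\]
As $j < k$, there is such an $i$ for every $I$ of size $j$. Hence every balanced $j$-cycle satisfies
\begin{equation} \label{eq:bochner}
\|D\alpha\|^2 \geq 2(1 - \lambda)\|\alpha\|^2.
\end{equation}

If the lemma fails, there is a non-zero balanced $j$-cycle $\alpha$ on $K$ which is orthogonal to all the boundaries in question. Write $D\alpha = \beta_{\mathrm{in}} + \beta_{\mathrm{out}}$, where the two terms are supported on the cells inside and outside $K$. We claim that $\|\beta_{\mathrm{in}}\| \leq \|\beta_{\mathrm{out}}\|$.

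If $j + 1 = k$, then $\beta_{\mathrm{in}} = 0$. Otherwise, $\beta_{\mathrm{in}}$ is orthogonal to all balanced chains on $K$. For each type $s$ of dimension $j+1$, it therefore takes a constant value $b$ on $X = \{x : (x,s) \in K\}$. Suppose that $X \neq \emptyset$. Thickness and \eqref{eq:mix}, applied in a direction not used by $s$, give $(1 - \eta_{j+1})\mu(X) \leq \mu(X)^2 + \lambda \mu(X)$, so $\mu(X) \geq 1/2$. The formula for $D$ shows that $D\alpha(\cdot, s)$ has mean zero. By the Cauchy--Schwarz inequality,
\[b^2 \mu(X) = \frac{(\EE_x \beta_{\mathrm{out}}(x,s))^2}{\mu(X)} \leq \frac{1 - \mu(X)}{\mu(X)}\, \EE_x \beta_{\mathrm{out}}(x,s)^2 \leq \EE_x \beta_{\mathrm{out}}(x,s)^2,\]
which proves the claim.

For any cell $\tau$, the quantity $D\alpha(\tau)^2$ is at most $2k$ times the sum of $\alpha(\sigma)^2$ over the facets $\sigma$ of $\tau$. Each $\sigma$ in the support of $\alpha$ lies in $K$, so each of its at most $2k$ fans has at most an $\eta_j$-proportion of its cells outside $K$. Thus $\|\beta_{\mathrm{out}}\|^2 \leq 4k^2 \eta_j \|\alpha\|^2 \leq \frac12 \|\alpha\|^2$. It follows that $\|D\alpha\|^2 \leq \|\alpha\|^2$, contradicting \eqref{eq:bochner}.
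\end{proof}

These two lemmas allow us to map $\RR^k$ back into $Y$, at the level of chains, while avoiding the fibres of $\varphi$. A fixed point argument then gives a contradiction.

\begin{lemma} \label{lem:strong}
If \eqref{eq:strong} holds, then $Y$ has the $c_0$-topological overlap property.
\end{lemma}

\begin{proof}
Suppose that $\varphi : Y \rightarrow \RR^k$ is a counterexample and let $B$ be a $k$-simplex containing $\varphi(Y)$. The images of closed cells are compact, so every point has a neighbourhood meeting the images of less than a $c_0$-proportion of the $k$-cells. Triangulate $B$ so finely that, for each simplex $\nu$, the union $\st(\nu)$ of the closed simplices containing $\nu$ lies in such a neighbourhood.

Let $K_\nu$ be the union of all thick subcomplexes containing no $k$-cell whose image meets $\st(\nu)$. Then $K_\nu$ is thick, and it is non-empty by Lemma~\ref{lem:prune}. If $\nu \subseteq \nu'$, then $\st(\nu') \subseteq \st(\nu)$, so $K_\nu \subseteq K_{\nu'}$. Every cell of a thick complex is a face of one of its $k$-cells, so
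\begin{equation} \label{eq:avoid}
\varphi(K_\nu) \cap \st(\nu) = \emptyset.
\end{equation}

We construct a chain map $g : C_*(B; \RR) \rightarrow C_*(Y; \RR)$ such that $g(\nu)$ is supported on $K_\nu$ for all $\nu$ and is balanced when $0 < \dim \nu < k$. Send each vertex $v$ to any vertex of $K_v$. If $g$ has been defined on the proper faces of $\nu$, then $g(\partial\nu)$ is a balanced cycle on $K_\nu$, and Lemma~\ref{lem:fill} supplies $g(\nu)$.

Now take a simplicial approximation $\varphi'$ to $\varphi$ on a sufficiently fine simplicial subdivision of $Y$, so that $\varphi'(y)$ always lies in the smallest closed simplex containing $\varphi(y)$. It induces a chain map $\psi : C_*(Y;\RR) \rightarrow C_*(B;\RR)$. If $\nu$ appears in $\psi(\sigma)$, then $\varphi'(y)$ is interior to $\nu$ for some $y \in \sigma$, and so $\varphi(y) \in \st(\nu)$. By \eqref{eq:avoid}, $\nu$ does not appear in $\psi g(\nu)$. Hence $\psi g$ has trace zero in every dimension. But $B$ is contractible and $\psi g$ sends vertices to vertices, so the Hopf trace formula says that the alternating sum of these traces is $1$.
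\end{proof}

To pass to an arbitrary gap, we replace single steps by short walks.

\begin{proofof}{Theorem~\ref{thm:main}}
Let $m = \lceil 4\epsilon^{-1} \log(1/\lambda) \rceil$ and $T_i = (S_i \times \{0,1\})^m$, where the word $((a_1,b_1), \dots, (a_m,b_m))$ acts as $a_m^{b_m} \cdots a_1^{b_1}$. These families commute and $A_{T_i} = (\frac12(\mathrm{Id} + A_{S_i}))^m$. For $u$ of mean zero, we have $\|\frac12(u + A_{S_i}u)\|^2 \leq (1 - \epsilon/2)\|u\|^2$. Therefore, $Y' = Y(\Omega; T_1, \dots, T_k)$ satisfies \eqref{eq:strong}.

We define a continuous map $\pi$ from $Y'$ to $Y = Y(\Omega; S_1, \dots, S_k)$. Cut each cell $(x, (\tau_i)_{i \in I})$ into $m^{|I|}$ equal subcubes, indexed by $r \in [m]^I$. Let $(a_i, b_i)$ be the $r_i$th letter of $\tau_i$, and let $x'$ be obtained from $x$ by applying the first $r_i - 1$ letters of each $\tau_i$. Rescale the $r$th subcube and send it into the cell $(x', (a_i)_{i \in I})$, multiplying the $i$th coordinate by $b_i$. These maps agree on common faces.

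For fixed $r$, a uniformly random $k$-cell of $Y'$ gives a uniformly random $k$-cell $(x', (a_i))$ of $Y$. Given $\varphi : Y \rightarrow \RR^k$, Lemma~\ref{lem:strong} yields a point covered under $\varphi\pi$ by a $c_0$-proportion of the $k$-cells of $Y'$. By the union bound over $r$, this point is covered under $\varphi$ by a $c_0 m^{-k}$-proportion of the $k$-cells of $Y$.
\end{proofof}

Conlon's conjecture follows by filling each square with half of an octahedron.

\begin{proofof}{Theorem~\ref{thm:conlon}}
Let $S_1 = S_2 = S \times S$, where $(a,b)$ acts on $\ZZ_2^t$ by adding $a + b$. The averaging operator is $A_S^2$, so both families have gap $\epsilon$. Consider the square of $Y(\ZZ_2^t; S_1, S_2)$ with corners $x$, $x + a + b$, $x + a + b + c + e$ and $x + c + e$. Cut it into four triangles meeting at its centre, and label the centre by $x + a + c$. Each triangle then has labels $w + p$, $w + q$, $w + r$, where $(w; p,q,r)$ is, respectively,
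\[(x + a;\, a,b,c), \quad (x + a + b + c;\, c,e,b), \quad (x + a + c + e;\, b,a,e), \quad (x + c;\, e,c,a).\]
These labels span a face of $H = H(\ZZ_2^t, S)$, possibly of lower dimension. Extending affinely gives a continuous map from the square complex to $H$.

For a random square, each of the four tuples $(w;p,q,r)$ is uniformly distributed. If $p$, $q$ and $r$ are not distinct, enlarge $\{p,q,r\}$ at random to a three-element subset of $S$, which by symmetry is uniformly distributed. As $S$ is a Sidon set, each triple of $H$ has a unique representation $w + \{p,q,r\}$. Thus each of the four triangles is mapped into a uniformly random triple of $H$. Theorem~\ref{thm:main} and the union bound give the overlap constant $c_2\epsilon^2/4$.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:random}}
Split $S$ into $k$ families of size $8t$. By Hoeffding's inequality, a given non-trivial character has average greater than $1/2$ on a given family with probability at most $e^{-t}$. Hence a.a.s.~all $k$ families have gap $1/2$. Also, a.a.s.~no non-empty collection of at most $k+1$ of the chosen elements sums to zero. Each edge of $P_k(\ZZ_2^t, S)$ then has $k+1$ vertices and induces a path in $\Cay(\ZZ_2^t, S)$.

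Cut each $k$-cell of the cube complex into $k!$ simplices, one for each ordering of its directions, and map these affinely onto the corresponding edges of $P_k(\ZZ_2^t, S)$. An edge determines its path up to reversal, so it arises from at most two cubes. By Theorem~\ref{thm:main}, under any continuous map to $\RR^k$, some point is covered by at least $c_k 2^{-k-1} \cdot 2^t (8t)^k$ edges. There are at most $2^t(8kt)^k$ edges in all.
\end{proofof}

We turn to coboundary expansion. Let $G = \ZZ_2^t$ with $t \geq 2$. A {\it $(\rho, \kappa, L)$-code} consists of a list $s_1, \dots, s_d \in G$ and a non-empty list $\mathcal{T}$ of at most $d^2$ {\it tests} $(a,b,c) \in [d]^3$, each with $s_a + s_b + s_c = 0$, such that

\begin{enumerate}
\item every non-zero linear map $\ell : G \rightarrow \FF_2$ has $\ell(s_i) = 1$ for at least $\rho d$ values of $i$,
\item if $u : [d] \rightarrow \FF_2$ has $u(a) + u(b) + u(c) = 1$ for a $\xi$-proportion of the tests, then there is a linear map $\ell$ with $u(i) = \ell(s_i)$ for all but $\xi d/\kappa$ values of $i$,
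\item each index occurs at most $L|\mathcal{T}|/d$ times in $\mathcal{T}$.
\end{enumerate}

Such codes exist with $d = O(t)$, by the following result of Dinur, Evra, Livne, Lubotzky and Mozes~\cite{DELLM22} and, independently, Panteleev and Kalachev~\cite{PK22}.

\begin{lemma} \label{lem:ltc}
For infinitely many $N$, there is a binary linear code of length $N$, dimension $\Omega(N)$ and distance $\Omega(N)$, defined by $O(N)$ parity checks, such that each check involves $O(1)$ coordinates, each coordinate lies in $O(1)$ checks and every word at Hamming distance $r$ from the code violates $\Omega(r)$ checks.
\end{lemma}

To put this in our form, replace each check $x_1 + \dots + x_q = 0$ by new coordinates $y_0, \dots, y_q$, representing its partial sums, and the tests $(y_0,y_0,y_0)$, $(y_q,y_q,y_q)$ and $(y_{r-1}, x_r, y_r)$ for $1 \leq r \leq q$. A word failing $f$ tests violates at most $f$ of the old checks, so its old coordinates differ from a codeword in $O(f)$ places. Its new coordinates are then correct for all but $O(f)$ of the checks. Taking the $s_i$ to be the columns of a generator matrix, we get $(\rho,\kappa,L)$-codes with $\rho$, $\kappa$ and $L$ fixed, $t \rightarrow \infty$ and $d = O(t)$.

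Given a $(\rho,\kappa,L)$-code, list the triples $(x, x + s_i, x + s_i + s_j)$ with $x \in G$, once for each $(i,j) \in [d]^2$ and a further $\lceil d^2/|\mathcal{T}| \rceil$ times for each test beginning with $(i,j)$. Each of these two kinds of entry makes up at least a third of the list. Discarding the entries with a repeated vertex leaves a Cayley hypergraph $H$ with at most $9d^2$ triples at each vertex. The first part of Theorem~\ref{thm:cob} is therefore a consequence of the following result.

\begin{theorem} \label{thm:code}
The hypergraph $H$ is an $\epsilon$-coboundary expander, where $\epsilon > 0$ depends only on $\rho$, $\kappa$ and $L$.
\end{theorem}

Throughout the proof, all implied constants depend only on $\rho$, $\kappa$ and $L$. A {\it labelling} is a function $w : G \times [d] \rightarrow \FF_2$ with $w(x,i) = w(x + s_i, i)$, which vanishes when $s_i = 0$. For example, $\delta g(x,i) = g(x) + g(x + s_i)$ is a labelling for any $g : G \rightarrow \FF_2$. We write $\|w\|$ for the density of the support and put $\dist(w) = \min_g \|w + \delta g\|$. We say that the square $(x,i,j)$ {\it fails} if
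\[w(x,i) + w(x + s_i, j) + w(x + s_j, i) + w(x,j) = 1,\]
and that a test $(a,b,c)$ {\it fails at $x$} if $w(x,a) + w(x + s_a, b) + w(x,c) = 1$. Let $\err(w)$ be the probability that a random square fails plus the probability that a random test fails at a random point. This quantity is subadditive and is unchanged by translating $w$ or adding $\delta g$.

We record two simple facts. By property 1, all non-trivial eigenvalues of the averaging operator of $s_1, \dots, s_d$ are at most $1 - 2\rho$, so
\begin{equation} \label{eq:cheeger}
\|\delta g\| \geq \rho \min(\|g\|, 1 - \|g\|).
\end{equation}
Moreover, if $u$ is a function of $i$ alone, then by property 3 it fails at most a proportion $\err(w) + L\|w + u\|$ of the tests. Since $\ell(s_i) = \delta\ell(x,i)$ for linear $\ell$, property 2 gives
\begin{equation} \label{eq:test}
\dist(w) = O(\err(w) + \|w + u\|).
\end{equation}
Our aim is to show that $\dist(w) = O(\err(w))$. We first do so when $\dist(w)$ is already known to be small.

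\begin{lemma} \label{lem:small}
There are $\theta, M > 0$, depending only on $\rho$, $\kappa$ and $L$, such that $\dist(w) \leq \theta$ implies $\dist(w) \leq M \err(w)$.
\end{lemma}

\begin{proof}
Choose $m$ with $(1 - \rho)^m \leq 1/8$ and let $\theta = 1/(128m)$. We may assume that $\|w\| \leq \theta$. Write $\zeta = \err(w)$.

Regard each $\tau \in T = ([d] \times \{0,1\})^m$ as a lazy walk, in which the letter $(i,b)$ moves along $s_i$ if $b = 1$ and stays put if $b = 0$. Write $x + \tau$ for the endpoint of the walk from $x$ and $\bar\tau$ for the reversed word. The averaging operator $A$ of $T$ has all its non-trivial eigenvalues in $[0, 1/8]$. Taking the trace shows that at most a proportion $2^{-t} + 1/8 < 1/2$ of the walks are closed. Also, every $U \subseteq G$ of density $p \leq 1/2$ satisfies
\begin{equation} \label{eq:leave}
\PP_{x, \sigma \in T}[x \in U,\ x + \sigma \notin U] \geq \tfrac78 p(1-p) \geq p/4.
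\end{equation}

Let $W(x,\tau)$ be the sum of $w$ along the walk $\tau$ from $x$. Choose $g : G \rightarrow \FF_2$ and $c : T \rightarrow \FF_2$, subject to $c(\tau) = c(\bar\tau)$, so as to minimise the density $e$ of
\[V(x,\tau) = W(x,\tau) + g(x) + g(x + \tau) + c(\tau).\]
Then $e \leq m\theta = 1/128$ and $V(x,\tau) = V(x + \tau, \bar\tau)$. The function
\[z(x,\sigma,\tau) = V(x,\sigma) + V(x + \sigma, \tau) + V(x + \tau, \sigma) + V(x,\tau)\]
is the sum of $w$ around the squares of an $m \times m$ grid, so it has density at most $m^2\zeta$.

Let $h(x) = \PP_\tau[V(x,\tau) = 1]$. Since changing $c$ on $\{\tau, \bar\tau\}$ cannot decrease $e$, each $V(\cdot,\tau)$ has density at most $1/2$. Since changing $g(x)$ cannot decrease $e$, we have $V(x,\tau) = 1$ for at most half of the walks $\tau$ which are not closed, so $h(x) \leq 3/4$.

If $V(x,\sigma) \neq V(x,\tau)$, then one of $V(x + \sigma,\tau)$, $V(x + \tau,\sigma)$ and $z(x,\sigma,\tau)$ is $1$. Hence
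\[\tfrac12 h(x) \leq 2h(x)(1 - h(x)) \leq 2Ah(x) + \PP_{\sigma,\tau}[z(x,\sigma,\tau) = 1].\]
Multiplying by $h(x)$ and averaging gives $\frac12 \EE h^2 \leq 2e^2 + \frac14 \EE h^2 + m^2\zeta$, that is, $\EE h^2 \leq 8e^2 + 4m^2\zeta$.

By \eqref{eq:leave}, the probability that $V(x,\tau) = 1$ and $V(x + \sigma,\tau) = 0$ is at least $e/4$. When this happens, either $z(x,\sigma,\tau) = 1$, or $V(x,\tau) = V(x,\sigma) = 1$, or $V(x + \tau,\bar\tau) = V(x + \tau,\sigma) = 1$. The last two events each have probability $\EE h^2$. Therefore,
\[e/4 \leq m^2\zeta + 2\EE h^2 \leq 16e^2 + 9m^2\zeta \leq e/8 + 9m^2\zeta,\]
so $e = O(\zeta)$.

Finally, replace $w$ by $w + \delta g$, so that $W = V + c$. For random $x$, $i$ and $\tau$, summing over a strip of at most $m$ squares shows that
\[w(x,i) + w(x + \tau, i) = W(x,\tau) + W(x + s_i, \tau)\]
with probability at least $1 - m\zeta$. The right-hand side vanishes with probability at least $1 - 2e$. By \eqref{eq:leave}, applied to the smaller level set of each $w(\cdot,i)$, there is a function $u$ of $i$ alone with $\|w + u\| = O(\zeta)$. Now apply \eqref{eq:test}.
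\end{proof}

To remove the smallness assumption, we compare $w$ with its translates.

\begin{lemma} \label{lem:global}
Every labelling satisfies $\dist(w) = O(\err(w))$.
\end{lemma}

\begin{proof}
We may assume that $\zeta = \err(w)$ is smaller than any fixed constant. Let $w^y(x,i) = w(x + y, i)$ and $\Delta(y) = \dist(w + w^y)$. Then $\Delta(0) = 0$ and $\Delta(y + y') \leq \Delta(y) + \Delta(y')$. By Lemma~\ref{lem:small}, $\Delta(y) \leq \theta$ implies $\Delta(y) \leq 2M\zeta \leq \theta/2$.

Let $\zeta_i$ be the probability that $(x,i,j)$ fails for random $x$ and $j$, so that $\EE_i \zeta_i \leq \zeta$. By definition,
\begin{equation} \label{eq:step}
\|w + w^{s_i} + \delta(w(\cdot,i))\| = \zeta_i,
\end{equation}
so $\Delta(s_i) \leq \zeta_i$. Fewer than $\rho d$ indices have $\zeta_i > \theta/2$, so by property 1 the remaining $s_i$ generate $G$. Adding these generators one at a time, we conclude that $\Delta(y) \leq 2M\zeta$ for \emph{every} $y \in G$. Choose functions $g_y$, with $g_0 = 0$, such that
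\begin{equation} \label{eq:gy}
\|w + w^y + \delta g_y\| \leq 2M\zeta.
\end{equation}

For any $y$ and $y'$, the function $x \mapsto g_{y + y'}(x) + g_y(x + y') + g_{y'}(x)$ has coboundary of density at most $6M\zeta$. By \eqref{eq:cheeger}, it is within $O(\zeta)$ of a constant. Consider the permutations of $G \times \FF_2$ given by
\[\phi_{y,b}(x,v) = (x + y,\ v + g_y(x) + b) \qquad (y \in G,\ b \in \FF_2).\]
Any two of them differ at every point. We have just seen that the composition $\phi_{y,b}\phi_{y',b'}$ agrees with some $\phi_{y+y',b''}$ outside an $O(\zeta)$-proportion of the points, and we define this to be their product. The triangle inequality shows that the product is associative. We therefore obtain a group $\widehat{G}$, a central extension of $G$ by $\{\phi_{0,0}, \phi_{0,1}\}$. Its commutators define a bilinear form $\omega$ on $G$.

We claim that this extension splits. Let $X_i(x,v) = (x + s_i, v + w(x,i))$. This is an involution, and $X_i$ and $X_j$ commute at $(x,v)$ unless the square $(x,i,j)$ fails. By \eqref{eq:cheeger}, \eqref{eq:step} and \eqref{eq:gy}, $X_i$ agrees with some $\widehat{s}_i = \phi_{s_i,b}$ outside an $O(\zeta + \zeta_i)$-proportion of the points. Call $i$ {\it good} if this proportion is at most $1/10$. All but an $O(\zeta)$-proportion of the indices are good.

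If $i$ is good, then the square of $\widehat{s}_i$ in $\widehat{G}$ agrees with the identity at some point, so it is the identity. Similarly, if $i$ and $j$ are good and $(x,i,j)$ fails for at most a tenth of all $x$, then $\widehat{s}_i$ and $\widehat{s}_j$ commute in $\widehat{G}$. Thus $\omega(s_i,s_j) = 0$ for all but an $O(\zeta)$-proportion of pairs. By property 1, a non-zero bilinear form is non-zero on at least a $\rho^2$-proportion of these pairs, so $\omega = 0$. Hence $\widehat{G}$ is abelian. It is generated by $\phi_{0,1}$ and the good $\widehat{s}_i$, so it has exponent two, which proves the claim.

After adding a constant to each $g_y$, we may therefore assume that, for all $y$ and $y'$, we have $g_y(x + y') = g_{y + y'}(x) + g_{y'}(x)$ for all but an $O(\zeta)$-proportion of $x$. Combining the case $y' = s_i$ with \eqref{eq:gy}, we see that
\[w(x + y, i) = \big(g_y(x) + g_{y + s_i}(x)\big) + \big(w(x,i) + g_{s_i}(x)\big)\]
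with probability $1 - O(\zeta)$ over $x$, $y$ and $i$. Fix an $x$ for which the same holds over $y$ and $i$, and put $f(x + y) = g_y(x)$. Then $w + \delta f$ is within $O(\zeta)$ of a function of $i$ alone, and \eqref{eq:test} completes the proof.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:code}}
If $s_i \neq 0$, then some non-zero linear map vanishes at $s_i$, since $t \geq 2$. By property 1, $s_j \notin \{0, s_i\}$ for at least $\rho d$ values of $j$. Together with \eqref{eq:cheeger}, this shows that the coboundary in $H$ of any function $g$ on vertices has norm at least $\frac{\rho^2}{9} \min(\|g\|, 1 - \|g\|)$.

Now let $\alpha$ be a function on the edges of $H$, and extend it by $\alpha(xx) = 0$. Then $\delta\alpha$ vanishes on the discarded entries of our list. Let $\xi$ be the probability that $\delta\alpha = 1$ on a random entry of the full list, and put $w(x,i) = \alpha(x, x + s_i)$. A square is the sum of two entries of the first kind and a test corresponds to an entry of the second kind, so $\err(w) \leq 9\xi$. By Lemma~\ref{lem:global}, there is $g$ with $\|w + \delta g\| = O(\xi)$.

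For a random entry $(x, x + s_i, x + s_i + s_j)$, property 3 now shows that $\alpha + \delta g$ vanishes on both $(x, x + s_i)$ and $(x + s_i, x + s_i + s_j)$ with probability $1 - O(\xi)$. When it does, it also vanishes on the third pair unless $\delta\alpha = 1$. If $p$ is the proportion of entries retained in $H$, it follows that $\|\alpha + \delta g\| = O(\xi/p)$ in $H$, whereas $\|\delta\alpha\| = \xi/p$.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:cob}}
Only the lower bound remains. Suppose that a Cayley hypergraph is a coboundary expander and that its distinct triples form $N$ orbits under translation. No non-zero translation fixes a triple, so each vertex lies in $3N$ distinct triples. From each orbit, pick a triple $\{0, s, s + s'\}$. The bilinear forms $B$ on $\ZZ_2^t$ which vanish identically on each of the planes $\langle s, s' \rangle$ form a space of dimension at least $t^2 - 4N$.

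For such a form, $\alpha(xy) = B(x, x + y)$ is well defined on edges, and $\delta\alpha(x, x + s, x + s + s') = B(s,s') = 0$. Hence $\alpha = \delta g$ for some $g$. For any two edge differences $r$ and $r'$, we then have
\[B(r,r') = \alpha(r, r + r') + \alpha(0, r') = g(0) + g(r) + g(r') + g(r + r') = B(r', r).\]
The hypergraph is connected, so the edge differences span $\ZZ_2^t$ and $B$ is symmetric. Therefore, $t^2 - 4N \leq t(t+1)/2$, that is, $N \geq t(t-1)/8$.
\end{proofof}

\section{Further remarks}

{\bf The dependence on the gap.}

To see that the exponent in Theorem~\ref{thm:main} is sharp, let $t = km$ and let each $S_i$ be the standard basis of $\ZZ_2^t$, which has gap $\epsilon = 2/t$. Split the coordinates into $k$ blocks of size $m$ and read each block as an integer in binary. This maps the vertices to $\RR^k$, and we extend the map multilinearly over the cells. Fix $p \in \RR^k$. A random $k$-cell which has no direction in some block covers $p$ with probability at most $2^{-m}$. Otherwise, the cell has one direction in each block. If this is the digit of value $2^r$, then the corresponding coordinate of $p$ is covered with probability at most $2^{r + 2 - m}$, which is at most $4/m$ on average. The blocks are independent, so $p$ is covered by at most a proportion $2^{-m} + (4/m)^k = O_k(\epsilon^k)$ of the cells.

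\vspace{3mm}

{\bf The role of codes.}

Some use of locally testable codes in Theorem~\ref{thm:cob} is unavoidable. Take an $\epsilon$-coboundary expanding Cayley hypergraph and any function $u$ on its edge differences, and put $\alpha(xy) = u(x + y)$. If $u$ has odd sum on a $\xi$-proportion of the triples, then $\|\alpha + \delta g\| \leq \xi/\epsilon$ for some $g$. Writing $v = (-1)^g$ and letting $s$ be the difference of a random edge, this says that
\[\sum_\chi \widehat{v}(\chi)^2\, \EE_s (-1)^{u(s)} \chi(s) \geq 1 - 2\xi/\epsilon.\]
Hence $u$ is within $\xi/\epsilon$ of a linear map, so the edge differences form a weighted locally testable code. Together with Theorem~\ref{thm:code}, this is a two-dimensional counterpart of the correspondence between codes of large distance and expanding Cayley graphs over $\ZZ_2^t$. A different description of locally testable codes in terms of Cayley graphs was given by Gopalan, Vadhan and Zhou~\cite{GVZ13}.

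\vspace{3mm}

{\bf Higher uniformities.}

Theorem~\ref{thm:main} cannot give bounded degree when $k \geq 3$. If three transitive permutation groups commute with one another, then each of the last two is the full centraliser of the first. They are therefore equal and abelian, and a constant gap then requires logarithmically many generators~\cite{AR94}.

We leave two questions open. The first is whether the higher-uniformity hypergraphs of Conlon, Tidor and Zhao~\cite{CTZ20}, which differ from those in Corollary~\ref{cor:random}, are also topological expanders. The second is whether Theorem~\ref{thm:cob} extends to dimension $k \geq 3$, with $O(t^k)$ or even $t^{O(1)}$ faces at each vertex. This seems to require codes for which the relations among the tests are themselves locally testable.

\begin{thebibliography}{99}

\bibitem{AR94} N. Alon and Y. Roichman, Random Cayley graphs and expanders, {\it Random Structures Algorithms} {\bf 5} (1994), 271--284.

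\bibitem{BS24} U. Bader and R. Sauer, Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group, preprint, 2024.

\bibitem{BG08} J. Bourgain and A. Gamburd, Uniform expansion bounds for Cayley graphs of $SL_2(\FF_p)$, {\it Ann. of Math.} {\bf 167} (2008), 625--642.

\bibitem{C19} D. Conlon, Hypergraph expanders from Cayley graphs, {\it Israel J. Math.} {\bf 233} (2019), 49--65.

\bibitem{CTZ20} D. Conlon, J. Tidor and Y. Zhao, Hypergraph expanders of all uniformities from Cayley graphs, {\it Proc. Lond. Math. Soc.} {\bf 121} (2020), 1311--1336.

\bibitem{DLW24} Y. Dikstein, S. Liu and A. Wigderson, Sparser abelian high dimensional expanders, arXiv:2411.08839.

\bibitem{DELLM22} I. Dinur, S. Evra, R. Livne, A. Lubotzky and S. Mozes, Locally testable codes with constant rate, distance, and locality, in STOC 2022, arXiv:2111.04808.

\bibitem{DLV24} I. Dinur, T.-C. Lin and T. Vidick, Expansion of higher-dimensional cubical complexes with application to quantum locally testable codes, arXiv:2402.07476.

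\bibitem{DKW18} D. Dotterrer, T. Kaufman and U. Wagner, On expansion and topological overlap, {\it Geom. Dedicata} {\bf 195} (2018), 307--317.

\bibitem{EK16} S. Evra and T. Kaufman, Bounded degree cosystolic expanders of every dimension, in STOC 2016, arXiv:1510.00839.

\bibitem{G73} H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, {\it Ann. of Math.} {\bf 97} (1973), 375--423.

\bibitem{G23} L. Golowich, From Grassmannian to simplicial high-dimensional expanders, in FOCS 2023.

\bibitem{GVZ13} P. Gopalan, S. Vadhan and Y. Zhou, Locally testable codes and Cayley graphs, arXiv:1308.5158.

\bibitem{G10} M. Gromov, Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry, {\it Geom. Funct. Anal.} {\bf 20} (2010), 416--526.

\bibitem{HR26} M. Hopkins and A. Ray, A simple sub-polynomial degree coboundary expander, arXiv:2605.22173.

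\bibitem{JL00} B. W. Jordan and R. Livn\'e, The Ramanujan property for regular cubical complexes, {\it Duke Math. J.} {\bf 105} (2000), 85--103.

\bibitem{KKL16} T. Kaufman, D. Kazhdan and A. Lubotzky, Isoperimetric inequalities for Ramanujan complexes and topological expanders, {\it Geom. Funct. Anal.} {\bf 26} (2016), 250--287.

\bibitem{KT19} G. Kun and A. Thom, Inapproximability of actions and Kazhdan's property (T), preprint, 2019.

\bibitem{LM06} N. Linial and R. Meshulam, Homological connectivity of random 2-complexes, {\it Combinatorica} {\bf 26} (2006), 475--487.

\bibitem{M26} S. Mao, Abelian Cayley high-dimensional expanders with polylogarithmic degree, arXiv:2609.08937.

\bibitem{O26} OpenAI, Bounded-degree coboundary expanders in every dimension, preprint, 2026, available at github.com/openai/math.

\bibitem{PK22} P. Panteleev and G. Kalachev, Asymptotically good quantum and locally testable classical LDPC codes, in STOC 2022.

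\end{thebibliography}

\end{document}
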